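\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,bm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem1}{Theorem}
\newtheorem{corollary1}[theorem1]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\I}{\mathscr{I}}
\newcommand{\m}{\bm{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cc}{\curvearrowright}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\End}{\operatorname{End}}

\begin{document}
\title[Cost, stability, and Schmidt's problem]{Inner amenable groups: higher dimensional cost, stability, and Schmidt's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tucker-Drob proved that inner amenable groups have fixed price one. We extend this from graphs to complexes of every dimension. As a consequence, under the usual finiteness assumption, the mod $p$ homology growth and torsion growth of an inner amenable group vanish in all degrees along every Farber sequence.

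We also solve Schmidt's problem. Every inner amenable group which is ICC, torsionfree, or residually finite has a free ergodic action with a nontrivial central sequence in its full group. For a general inner amenable group this holds after dividing by a finite normal subgroup, and an example shows that this step cannot be omitted. Finally, we characterize the countable groups which are stable in the sense of Jones and Schmidt by their unitary representations.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Inner amenability}
Throughout, $G$ is a countable group. A {\bf mean} is a finitely additive probability measure defined on all subsets of a set. We call a mean on $G$ {\bf central} if it is invariant under conjugation, and $G$ is {\bf inner amenable} if it has an atomless central mean.

In \cite{TD}, Tucker-Drob showed that every free probability measure preserving (p.m.p.) action of an inner amenable group has cost one. For linear groups he also answered a question of Schmidt and characterized stability. We extend the first result to all dimensions, and we treat the other two problems without the assumption of linearity.

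\subsection{Fixed price one in every dimension}
By a {\bf $G$-complex} we mean a simplicial complex $\Sigma$ on whose simplices $G$ acts freely with finitely many orbits. Let $\Sigma^{[j]}$ denote its $j$th barycentric subdivision. The vertices of each simplex $\sigma=(v_0,\dots,v_k)$ of $\Sigma^{[3]}$ are simplices of $\Sigma^{[2]}$, and we order them by inclusion.

Let $G\cc(X,\mu)$ be a p.m.p.\ action. A {\bf labelling} assigns measurably to $x\in X$ and to a vertex $v$ of $\Sigma^{[3]}$ an element $c(x,v)\in G$, with $c(gx,gv)=gc(x,v)$. Write $c(x,\sigma)=(c(x,v_0),\dots,c(x,v_k))$. Identify the quotient $(X\times G^{k+1})/G$ with $X\times\{1\}\times G^k$, carrying the product of $\mu$ with counting measure. The {\bf volume} $\vol(c)$ is the measure of the set of all orbits $[x,c(x,\sigma)]$, summed over all dimensions $k$. Thus a labelling is an equivariant random simplicial map into the bar construction, and its volume is the size of its image.

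\begin{theorem1}\label{thm:vol}
Let $G$ be inner amenable and let $\Sigma$ be a $G$-complex. Then every free p.m.p.\ action of $G$ admits labellings of arbitrarily small volume.
\end{theorem1}

\begin{remark}
The one dimensional case is the fixed price theorem \cite[Theorem 5.(2)]{TD}. Indeed, if $G$ is finitely generated, take $\Sigma$ to be a connected graph. The labelled edges then form a graphing of cost at most $\vol(c)$ for the restriction of the orbit relation to the complete section $\{c(x,v)^{-1}x\}$. Hence the action has cost at most $1+\vol(c)$. Infinitely generated groups are handled by exhaustion, using pseudocost \cite[Appendix A]{TD}.
\end{remark}

A sequence $(\Gamma_i)$ of finite index subgroups of $G$ is {\bf Farber} if, for each $g\neq1$, the proportion of points of $G/\Gamma_i$ fixed by $g$ tends to $0$. The proof of Theorem \ref{thm:vol} gives the following.

\begin{corollary1}\label{cor:hom}
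Let $G$ be an inner amenable group of type $\mathrm{FP}_{n+1}$ and let $(\Gamma_i)$ be a Farber sequence. Then, for every field $\F$,
\[
\lim_i\frac{\dim_{\F}H_n(\Gamma_i;\F)}{[G:\Gamma_i]}=0
\qquad\text{and}\qquad
\lim_i\frac{\log|H_n(\Gamma_i;\Z)_{\mathrm{tors}}|}{[G:\Gamma_i]}=0 .
\]
\end{corollary1}

Tucker-Drob recently proved that all $\ell^2$-Betti numbers of inner amenable groups vanish \cite{TD26}. This is the characteristic zero counterpart of Corollary \ref{cor:hom}, and its proof uses von Neumann dimension. For positive characteristic and torsion, Uschold \cite{Us} treated degree one for virtually torsionfree groups. Torsion growth of amenable groups was treated in \cite{KKN}. The method of bounding homology by passing to a small model is developed in \cite{ABFG,LLMSU}, and the use of amenable stabilizers goes back to \cite{CG}. The new ingredient here is the following statement, whose proof elaborates on that of \cite[Theorem 9]{TD}.

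\begin{theorem1}\label{thm:sub}
Let $G$ be inner amenable, let $\Sigma$ be a $G$-complex, and let $N\in\N$. One can assign to each vertex $v$ of $\Sigma^{[3]}$ an amenable subgroup $B_v\leq G$ with at least $N$ elements, so that $B_{gv}=gB_vg^{-1}$ and $B_{v_0}\leq\dots\leq B_{v_k}$ for every simplex $(v_0,\dots,v_k)$.
\end{theorem1}

\subsection{Schmidt's problem}
The group $G$ has the {\bf Schmidt property} if it has a free ergodic p.m.p.\ action whose full group contains an asymptotically central sequence $(T_n)$ with $\mu(\{x:T_nx\neq x\})\to1$. Such a group is inner amenable \cite{JS}, and Schmidt asked whether the converse holds \cite[Problem 4.6]{Sch}.

Our answer involves the {\bf inner radical} $\I(G)$ of \cite{TD}. This is the largest normal subgroup of $G$ carrying a mean which is invariant under its own left translations and under conjugation by $G$.

\begin{theorem1}\label{thm:yes}
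Let $G$ be inner amenable. Suppose that $\I(G)$ is infinite, or that some finite index subgroup of $G$ meets $\I(G)$ trivially. Then $G$ has the Schmidt property.
\end{theorem1}

A positive answer was known for linear groups \cite[Theorem 15]{TD}, and more generally, by work of Kida and Tucker-Drob, for groups with infinite AC-center \cite{KT2}. These groups all have infinite inner radical by \cite[Theorems 13 and 14]{TD}.

\begin{corollary1}\label{cor:yes}
An inner amenable group which is ICC, torsionfree, or residually finite has the Schmidt property. An arbitrary countable group is inner amenable if and only if its quotient by some finite normal subgroup has the Schmidt property.
\end{corollary1}

\begin{proof}
We may assume that $\I(G)$ is finite. It is then trivial in the first two cases, and meets a finite index subgroup trivially in the third. For the last statement, inner amenability is insensitive to finite normal subgroups, and $\I(G/\I(G))=1$ by \cite[Theorem 13]{TD}.
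\end{proof}

The finite normal subgroup is a real obstruction. Following \cite{KT1}, call $G$ {\bf orbitally inner amenable} if some free ergodic p.m.p.\ action of $G$ has an inner amenable orbit equivalence relation. This is implied by the Schmidt property.

\begin{theorem1}\label{thm:no}
For each odd prime $p$ there is an inner amenable group $G$, with $\I(G)$ central of order $p$, which does not have the Schmidt property and is not even orbitally inner amenable.
\end{theorem1}

Since $G/\I(G)$ has the Schmidt property, neither property passes to finite central extensions. This answers \cite[Question 5.16]{KT1}. Our example is not finitely generated, and we do not know whether a finitely generated one exists.

\subsection{Stability}
The group $G$ is {\bf stable} if it has a free ergodic p.m.p.\ action whose orbit equivalence relation absorbs the ergodic hyperfinite $\mathrm{II}_1$ relation under direct product. Stable groups have the Schmidt property, but inner amenable groups need not be stable \cite{Ki1}. Stability has been related to relative property (T) for central extensions \cite{Ki2} and characterized by it for linear groups \cite[Theorem 16]{TD}. The following criterion applies to all groups.

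\begin{theorem1}\label{thm:stable}
A countable group $G$ is stable if and only if there are a unitary representation $\pi$ of $G$ on a Hilbert space $\mathcal H$ and unit vectors $\eta_n\in\ell^2(G,\mathcal H)$ such that
\begin{enumerate}
\item[(S1)] $\sum_{g}\|\pi(s)\eta_n(g)-\eta_n(sgs^{-1})\|^2\to0$ for every $s\in G$;
\item[(S2)] $\liminf_n\sum_{g}\|\pi(g)\eta_n(g)-\eta_n(g)\|^2>0$.
\end{enumerate}
\end{theorem1}

Theorem \ref{thm:stable} is the first step toward Theorem \ref{thm:yes}. It shows that the central means of a group which is not stable are rigid. In \S\ref{sec:yes} we use this rigidity to find a central mean whose independent samples commute, and from that mean we build the action.

\section{Preliminaries}

\subsection{Means}
Products of means are defined by iterated integration: $(\m\otimes\bm n)(A)=\int\bm n(\{h:(g,h)\in A\})\,d\m(g)$. If $\m$ is central, then $\m^{\otimes k}$ is invariant under conjugating each coordinate separately. The convolution $\m*\bm n$ is the image of $\m\otimes\bm n$ under multiplication. It is associative and preserves centrality. We use two standard facts (see \cite[\S4.1 and \S5.2]{TD}).
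\begin{enumerate}
\item[(M1)] If a nonamenable group preserves a mean on a set, then almost every point has nonamenable stabilizer.
\item[(M2)] (Day's convexity argument.) An invariant mean can be approximated on finitely many bounded functions by a finitely supported probability measure which is almost invariant in $\ell^1$ under finitely many group elements. This measure can be chosen inside any given conull set.
\end{enumerate}
Put $p^s(g)=p(sgs^{-1})$. A sequence $(p_n)$ of finitely supported probability measures on $G$ is {\bf asymptotically central} if $\|p_n^s-p_n\|_1\to0$ for all $s\in G$.

\begin{lemma}\label{lem:diff}
Let $D$ be a normal subgroup of $G$. If some central mean on $G$ is invariant under left translation by $D$, then there is such a mean concentrating on $D$. Consequently, such a mean exists if and only if $D\leq\I(G)$.
\end{lemma}

\begin{proof}
For nonnegative $a\in\ell^1(G)$ put $\phi(a)=a*\check a/\|a\|_1$, where $\check a(g)=a(g^{-1})$ and $\phi(0)=0$. Then $\|\phi(a)-\phi(b)\|_1\leq3\|a-b\|_1$. Hence $p\mapsto\sum_{C\in G/D}\phi(1_Cp)$ is a Lipschitz map from probability measures on $G$ to probability measures on $D$. It commutes with conjugation by $G$ and with left translation by $D$. Apply it to the measures given by (M2) and take a cluster point.
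\end{proof}

\subsection{Local sections}\label{sec:local}
Let $G\cc(X,\mu)$ be a p.m.p.\ action. A {\bf local section} is a measurable map $v:A\to G$, with $A\subseteq X$, such that $v^0(x)=v(x)x$ is injective. The map $v^0$ then preserves measure. The local sections with domain $X$ form the full group of $G\ltimes X$.

A sequence of sets $(A_n)$ is {\bf asymptotically invariant} if $\mu(sA_n\triangle A_n)\to0$ for all $s\in G$. A sequence $(v_n)$ of local sections is {\bf asymptotically equivariant} if its domains are asymptotically invariant and, for each $s$, the set where $v_n(sx)\neq sv_n(x)s^{-1}$ has measure tending to $0$. Off this set we have $v_n^0(sx)=sv_n^0(x)$. It follows that images and preimages under $v_n^0$ of asymptotically invariant sequences are asymptotically invariant, and that the inverse sections are asymptotically equivariant. If $v_n$ has disjoint domain and range, its {\bf swap} is the involution which equals $v_n$ on the domain, the inverse section on the range, and $1$ elsewhere. The swaps are again asymptotically equivariant.

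A sequence $(T_n)$ in the full group is {\bf asymptotically central} if it is asymptotically equivariant and $\mu(T_n^0B\triangle B)\to0$ for every measurable $B$. It is a {\bf stability sequence} if also $\mu(T_n^0A_n\triangle A_n)\not\to0$ for some asymptotically invariant $(A_n)$. By \cite{JS} and \cite[Theorem 1.4]{Ki2}, $G$ is stable if and only if some p.m.p.\ action of $G$, not necessarily free or ergodic, has a stability sequence.

\subsection{A coupling}
We use a well known simultaneous coupling of probability measures; see \cite{AS}. Let $w=(w(l))$ be independent exponential variables of mean $1$, indexed by a countable set. For a finitely supported probability measure $p$ on this set, let $\tau_p(w)$ be the index $l$ minimizing $w(l)/p(l)$. For $l$ in the supports of $p$ and $q$, conditioning on $w(l)$ gives
\begin{equation}\label{eq:c1}
\P(\tau_p=\tau_q=l)=\Big(\sum_h\max\Big\{\frac{p(h)}{p(l)},\frac{q(h)}{q(l)}\Big\}\Big)^{-1}\geq\frac{\min\{p(l),q(l)\}}{1+\frac12\|p-q\|_1}.
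\end{equation}
In particular $\tau_p$ has law $p$, and summing over $l$ yields
\begin{equation}\label{eq:c2}
\P(\tau_p\neq\tau_q)\leq\|p-q\|_1 .
\end{equation}

Let $N$ be a normal subgroup of $G$. Let $W_N=(0,\infty)^N$ carry the product of the exponential measures and the action $(sw)(g)=w(s^{-1}gs)$.

\begin{lemma}\label{lem:select}
Let $(p_n)$ be asymptotically central and supported on $N$. Put $\tau_n=\tau_{p_n}$ and $E_n=\{w\in W_N:\tau_n(\tau_n(w)w)=\tau_n(w)\}$. Then:
\begin{enumerate}
\item[(i)] $\P(\tau_n(sw)\neq s\tau_n(w)s^{-1})\leq\|p_n^s-p_n\|_1$;
\item[(ii)] $\P(E_n\cap\{\tau_n=g\})\geq p_n(g)/(1+\frac12\|p_n^g-p_n\|_1)\geq p_n(g)/2$;
\item[(iii)] the restrictions $\tau_n|_{E_n}$ are asymptotically equivariant local sections.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\tau_p(sw)=s\tau_{p^s}(w)s^{-1}$. So (i) follows from \eqref{eq:c2}, and (ii) follows from \eqref{eq:c1} because $p^g(g)=p(g)$. A point $w\in E_n$ is recovered from $w'=\tau_n(w)w$ as $\tau_n(w')^{-1}w'$, so $w\mapsto w'$ is injective and measure preserving on $E_n$. By (i), outside a set of measure tending to $0$, the map $\tau_n$ is $s$-equivariant at both $w$ and $w'$. For such $w$ we have $sw\in E_n$. This proves (iii).
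\end{proof}

\section{Higher dimensional cost}

\subsection{Proof of Theorem \ref{thm:sub}}
It suffices to assign equivariantly to the vertices $v$ of $\Sigma^{[2]}$ subgroups $A_v$ with at least $N$ elements, so that $B_\sigma=\langle A_v:v\in\sigma\rangle$ is amenable for each simplex $\sigma$ of $\Sigma^{[2]}$.

In a barycentric subdivision, the vertices of a simplex lie in distinct orbits. Moreover, if vertices $v$ and $gv$ of $\Sigma^{[2]}$ have a common neighbor $u$, then $g=1$. Indeed, as simplices of $\Sigma^{[1]}$, they both contain $u$ or are both contained in $u$, and in either case $g$ fixes a vertex of $\Sigma^{[1]}$. Let $v_1,\dots,v_r$ represent the vertex orbits of $\Sigma^{[2]}$. For $i\leq j$ there is thus at most one $s_{ij}\in G$ with $v_i$ adjacent to $s_{ij}v_j$. Put $s_{ij}=1$ if there is none, as happens when $i=j$. Fix an atomless central mean $\m$.

\emph{Case 1: for every $k$, $\m^{\otimes k}$-almost every tuple generates an amenable group.} Given a tuple of length $rN$, split it into $r$ blocks of length $N$, and let $A_{v_i}$ be generated by the $i$th block. Almost every tuple has distinct entries. For a fixed simplex $\sigma$, the group $B_\sigma$ is generated by conjugates of distinct blocks by fixed elements of $G$, so it is amenable for almost every tuple. Since there are finitely many orbits of simplices, some tuple works.

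\emph{Case 2: for some $k$, the tuples generating nonamenable groups have positive measure.} Let $L_1,\dots,L_l$ be nonamenable subgroups of $G$. Applying (M1) to their conjugation actions on $G^k$, we find a nonamenable subgroup $K$ with every $L_a\cap C_G(K)$ nonamenable.

We use this to choose nonamenable groups $K_{j,b}$, for $j\leq r$ and $b\leq N$, in lexicographic order. At step $(j,b)$, apply the observation to the groups $s_{ij}^{-1}K_{i,a}s_{ij}$ with $(i,a)$ earlier, and call the result $K_{j,b}$. Then replace each earlier $K_{i,a}$ by its intersection with the centralizer of $s_{ij}K_{j,b}s_{ij}^{-1}$, which is still nonamenable.

At the end, successively pick $g_{i,a}\in K_{i,a}$ outside the abelian group $\langle g_{i,1},\dots,g_{i,a-1}\rangle$. The group $A_{v_i}=\langle g_{i,1},\dots,g_{i,N}\rangle$ is abelian with at least $N$ elements, and the groups at adjacent vertices commute. So every $B_\sigma$ is abelian. \qed

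\subsection{Proof of Theorem \ref{thm:vol}}
Freeness is used only through the following consequence of the Ornstein--Weiss theorem \cite{OW}.
\begin{enumerate}
\item[$(*)$] If $B\leq G$ is amenable, $P\subseteq B$ is finite, and $\delta>0$, then there is a measurable $f:X\to B$ with $f(bx)=bf(x)$ for all $b\in P$ and all $x$ outside a set of measure $\delta$.
\end{enumerate}
To see this, take a large finite subrelation of the orbit relation of $B$, choose a base point in each class, and let $f(x)$ carry the base point to $x$.

Let $\sigma_1,\dots,\sigma_t$ represent the orbits of simplices of $\Sigma^{[3]}$. Fix $N$, and take the groups $B_v$ from Theorem \ref{thm:sub}. Choose a set $P_j$ of $N$ elements lying in $B_v$ for every $v\in\sigma_j$. For one vertex $v$ in each orbit, choose $c(\cdot,v):X\to B_v$ by $(*)$, and put $c(x,gv)=gc(g^{-1}x,v)$. Taking the finite sets in $(*)$ large and $\delta$ small, we obtain a set $X_0$ of measure at least $1-1/N$ with
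\[
c(bx,\sigma_j)=b\,c(x,\sigma_j)\qquad(x\in X_0,\ b\in P_j,\ j\leq t).
\]

The map $\phi_j(x)=[x,c(x,\sigma_j)]$ is injective and measure preserving on each level set of $c(\cdot,\sigma_j)$. Hence the number of its preimages has integral $1$. For $x\in X_0$, the displayed equation shows that the points $bx$, $b\in P_j$, are distinct and have the same image as $x$. Therefore $\phi_j(X_0)$ has measure at most $1/N$, and so does $\phi_j(X\setminus X_0)$. We conclude that $\vol(c)\leq2t/N$, where $t$ does not depend on $N$. \qed

\subsection{Proof of Corollary \ref{cor:hom}}
For fixed $B$, $P$, and $\delta$, statement $(*)$ holds for $X=G/\Gamma_i$ once $i$ is large. Indeed, take a finitely supported probability measure $q$ on $B$ with $\|q*\delta_b-q\|_1$ small for $b\in P$. Put independent exponential variables $w$ on $X$, and let $f(x)=h^{-1}$, where $h$ minimizes $w(hx)/q(h)$ and ties are broken arbitrarily. For most $x$ the map $h\mapsto hx$ is injective on the finite set of elements involved. At these points \eqref{eq:c2} bounds the probability that $f(bx)\neq bf(x)$, so some $w$ works. Consequently, for each $G$-complex there are labellings $c_i$ over $G/\Gamma_i$ with $\vol(c_i)\to0$.

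Let $P_*$ be a free $\Z G$-resolution of $\Z$ which is finitely generated through degree $n+1$. Map it to the chain complex of a contractible free simplicial $G$-space, such as the infinite join of copies of $G$. The image of $P_{\leq n+1}$ is supported on a $G$-complex $\Sigma$. Subdividing gives an augmentation preserving chain map $P_{\leq n+1}\to C_*(\Sigma^{[3]})$.

Write $\Gamma=\Gamma_i$. The map $\sigma\mapsto c_i(1\Gamma,\sigma)$ is a $\Gamma$-chain map from $C_*(\Sigma^{[3]})$ to the bar resolution $\Z[G^{*+1}]$. The orbits of the tuples in its image span a subcomplex $Y_*$ of the coinvariants, of total rank $d_i=\vol(c_i)[G:\Gamma]$. The composition
\[
(P_{\leq n+1})_\Gamma\longrightarrow Y_*\longrightarrow\Z[G^{*+1}]_\Gamma
\]
comes from a map of free resolutions, so it induces an isomorphism on $H_n$ with coefficients in $\Z$ or $\F$. Thus $H_n(\Gamma)$ is a direct summand of $H_n(Y_*)$ for these coefficients, and $\dim_\F H_n(\Gamma;\F)\leq d_i$.

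For torsion we use Gabber's estimate. The torsion subgroup of $H_n(Y_*)$ embeds in that of $\operatorname{coker}\partial_{n+1}$, whose order divides each nonzero minor of $\partial_{n+1}$ of maximal size. The columns of $\partial_{n+1}$ have $\ell^1$-norm at most $n+2$. By Hadamard's inequality, this order is at most $(n+2)^{d_i}$. \qed

\section{Stability}

\subsection{Proof of Theorem \ref{thm:stable}}
Suppose that $(T_n)$ is a stability sequence for $G\cc(X,\mu)$, with sets $(A_n)$. Replace $A_n$ by $A_n\setminus(T_n^0)^{-1}A_n$ and pass to a subsequence. We may then assume that $T_n^0A_n\cap A_n=\emptyset$ and $\inf_n\mu(A_n)>0$. Let $\pi$ be the Koopman representation and put $\eta_n(g)=\mu(A_n)^{-1/2}1_{A_n\cap\{T_n=g\}}$. Asymptotic equivariance gives (S1). Since $\pi(g)\eta_n(g)\perp\eta_n(g)$, the sum in (S2) equals $2$.

Conversely, assume (S1) and (S2). We may take $\mathcal H$ separable and each $\eta_n$ finitely supported.

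\emph{Step 1: asymptotically equivariant swaps.} By (S1), the measures $p_n(g)=\|\eta_n(g)\|^2$ are asymptotically central. Take $\tau_n$ and $E_n\subseteq W_G$ from Lemma \ref{lem:select}. As in \cite{CW,Ki2}, let $G\cc\Omega$ be the Gaussian action of the real representation underlying $\pi$. Each unit vector $\xi$ gives a half space $\Omega(\xi)$, with $s\Omega(\xi)=\Omega(\pi(s)\xi)$. The measure of $\Omega(\xi)\setminus\Omega(\xi')$ is the angle between $\xi$ and $\xi'$ divided by the full angle, so it lies between $\frac18\|\xi-\xi'\|$ and $\frac14\|\xi-\xi'\|$.

Let $\xi_{n,g}=\eta_n(g)/\|\eta_n(g)\|$ when $p_n(g)>0$. In $Z=W_G\times\Omega$ consider
\[
C_n=\{(w,\omega):\omega\in\Omega(\xi_{n,\tau_n(w)})\},\qquad
A_n=\{z=(w,\omega)\in C_n:w\in E_n,\ \tau_n(w)z\notin C_n\}.
\]
Whenever both sides are defined,
\[
\|\pi(s)\xi_{n,g}-\xi_{n,sgs^{-1}}\|\leq2\|\pi(s)\eta_n(g)-\eta_n(sgs^{-1})\|/\|\eta_n(g)\| .
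\]
By (S1) and Cauchy--Schwarz, the $p_n$-average of the right side tends to $0$. Together with Lemma \ref{lem:select}.(i), this shows that $(C_n)$ is asymptotically invariant. By \S\ref{sec:local}, so is $(A_n)$. By Lemma \ref{lem:select}.(ii), the measure of $A_n$ is at least
\[
\frac1{16}\sum_gp_n(g)\|\pi(g)\xi_{n,g}-\xi_{n,g}\|\geq\frac1{32}\sum_g\|\pi(g)\eta_n(g)-\eta_n(g)\|^2,
\]
which stays away from $0$ for large $n$. The restriction of $\tau_n$ to $A_n$ is a local section whose range $B_n$ is disjoint from $A_n$. Let $T_n$ be its swap. The $T_n$ are finite valued and asymptotically equivariant.

\emph{Step 2: making the swaps converge weakly to the identity.} Let $X_0$ be a point and let $X_k=Z\times X_{k-1}$, with the diagonal action. Define measure preserving maps $\theta_k:X_k\to X_{k-1}$ by
\[
\theta_k(z,y)=\begin{cases}T_k(z)y&\text{if }z\in B_k,\\ y&\text{otherwise.}\end{cases}
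\]
If $z\in A_k$ and $g=T_k(z)$, then $gz\in B_k$ and $T_k(gz)=g^{-1}$. Hence
\begin{equation}\label{eq:theta}
\theta_k(gz,gy)=\theta_k(z,y).
\end{equation}
For fixed $s$, the identity $\theta_k(sz,sy)=s\theta_k(z,y)$ holds for all $y$, once $z$ avoids a set of measure tending to $0$. So we may recursively pass to a subsequence of $(T_n)$ and choose finite sets $S_1\subseteq S_2\subseteq\cdots$ exhausting $G$, with two properties. The map $\theta_k$ commutes with all of $S_k$ outside a set of measure $2^{-k}$, and $S_{k+1}$ contains the values of $T_k$.

Let $(X,\mu)$ be the inverse limit of the probability spaces $X_k$ along the maps $\theta_k$. The set
\[
Y_k=\{x=(x_j)\in X:\theta_j(sx_j)=sx_{j-1}\text{ for all }j>k\text{ and }s\in S_j\}
\]
has measure at least $1-2^{-k}$. For $x\in Y_k$ and $s\in S_{k+1}$, there is a unique point $sx\in X$ with $(sx)_j=sx_j$ for all $j\geq k$. This defines an action of $G$ almost everywhere, since a point is determined by any tail of its coordinates. The action preserves $\mu$: for large $k$, the law of $(sx)_k$ is within $2^{-k}$ of that of $x_k$, and this coordinate determines all earlier ones.

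Write $x_k=(z_k,y_k)$. On $A_k'=\{x\in Y_k:z_k\in A_k\}$ put $v_k(x)=T_k(z_k)$. The $k$th coordinate of $v_k(x)x$ is $v_k(x)x_k$, whose first entry $T_k^0(z_k)\in B_k$ determines $v_k(x)$. So $v_k$ is a local section with range disjoint from its domain. These sections are asymptotically equivariant, and $\liminf_k\mu(A_k')>0$. By \eqref{eq:theta}, $v_k^0$ fixes every coordinate $x_j$ with $j<k$. Their swaps therefore form a stability sequence, and $G$ is stable. \qed

\subsection{Groups which are not stable}

\begin{corollary}\label{cor:rigid}
Suppose that $G$ is not stable, and let $(\xi_n)$ be asymptotically invariant unit vectors in a unitary representation $\pi$. Let $(\m_n)$ be either an asymptotically central sequence of finitely supported probability measures, or a sequence of central means. Then $\int\|\pi(g)\xi_n-\xi_n\|^2\,d\m_n(g)\to0$.
\end{corollary}

\begin{proof}
In the first case, apply Theorem \ref{thm:stable} to subsequences of $\eta_n(g)=\m_n(\{g\})^{1/2}\xi_n$. The second case reduces to the first by (M2).
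\end{proof}

\begin{remark}
Taking $\m_n$ to be a translation invariant central mean on $\I(G)$ shows that $G$ is stable whenever $(G,\I(G))$ fails relative property (T). Suppose instead that this pair has property (T) and that every central mean concentrates on $\I(G)$, as is the case for linear groups. Then vectors satisfying (S1) are close to vectors $\eta$ supported on $\I(G)$ with $\pi(s)\eta(g)=\eta(sgs^{-1})$ for $s\in\I(G)$. Taking $s=g$ rules out (S2). This recovers \cite[Theorem 16]{TD}.
\end{remark}

\section{Commuting means and the Schmidt property}\label{sec:yes}

Call an atomless central mean $\m$ {\bf commuting} if it concentrates on the normal subgroup $\{h\in G:\m(C_G(h))=1\}$.

\subsection{Commutators}
For a central mean $\m$, let $O(\m)$ be the union of all finite sets $O\subseteq G$ such that $gOg^{-1}=O$ for $\m$-almost every $g$.

\begin{lemma}\label{lem:orbit}
If $G$ is not stable, then $\m(O(\m))=1$ for every central mean $\m$.
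\end{lemma}

\begin{proof}
Let $\pi$ be the conjugation representation on $\ell^2(G)$, and let $P$ be the projection onto the vectors fixed by the contraction $\pi(\m)=\int\pi(g)\,d\m$. A fixed vector $\xi$ satisfies $\int\|\pi(g)\xi-\xi\|^2\,d\m=0$. Each nonzero value of $\xi$ is isolated among its values, so the corresponding finite level set is preserved by almost every $g$. Thus $\xi$ is supported on $O(\m)$.

Choose asymptotically central $(p_n)$ with $p_n(O(\m))\to\m(O(\m))$, and let $\xi_n=p_n^{1/2}$. By the mean ergodic theorem, there are averages $\m_n$ of convolution powers of $\m$ with $\|\pi(\m_n)\xi_n-P\xi_n\|\to0$. Corollary \ref{cor:rigid} gives $\|\xi_n-P\xi_n\|\to0$. Hence $p_n(O(\m))\to1$.
\end{proof}

The next proof adapts the argument for the zero-two law \cite{Fo}.

\begin{lemma}\label{lem:02}
Let $\m$ be a central mean and let $h,c\in G$. If $B=\{g:h^{-1}ghg^{-1}=c\}$ has positive measure, then $c\in\I(G)$.
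\end{lemma}

\begin{proof}
For $A\subseteq B$ we have $\m(cA)=\m(h^{-1}Ah)=\m(A)$. So the infimum $\rho$ of the finitely additive measures $\m$ and $\delta_{c^{-1}}*\m$ has mass $\alpha>0$. With $u=(\delta_1+\delta_c)/2$ we can write $\m=u*\rho+\sigma$, where $\sigma\geq0$. Both $\rho$ and $\sigma$ are invariant under conjugation by $c$, so they commute with $u$. Expanding gives
\[
\m^{*k}=\sum_{j=0}^ku^{*j}*\nu_{k,j},\qquad\text{where }\nu_{k,j}\geq0\text{ has mass }\binom kj\alpha^j(1-\alpha)^{k-j}.
\]
Since $\|(\delta_c-\delta_1)*u^{*j}\|_1\to0$, we get $\|\delta_c*\m^{*k}-\m^{*k}\|\to0$. A cluster point of $(\m^{*k})$ is thus central and left invariant under $c$, hence under the normal closure of $c$. Now apply Lemma \ref{lem:diff}.
\end{proof}

\subsection{Existence of commuting means}
Recall that the FC-center of a group consists of the elements with finite conjugacy class, and that an FC-group is a group equal to its FC-center.

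\begin{proposition}\label{prop:mean}
If $G$ satisfies the hypotheses of Theorem \ref{thm:yes} and is not stable, then $G$ has a commuting mean.
\end{proposition}

\begin{proof}
Suppose first that a finite index subgroup $H$, which we may take normal, meets $\I(G)$ trivially. Condition the square of an atomless central mean on the nonnull set $\{(g,h):gH=hH\}$, and take its image under $(g,h)\mapsto g^{-1}h$. This gives an atomless central mean $\m$ on $H$. For $h\in O(\m)$, the commutator $h^{-1}ghg^{-1}$ takes finitely many values on a conull set of $g$. By Lemma \ref{lem:02}, each value of positive measure lies in $H\cap\I(G)=1$. So $\m$ is commuting, by Lemma \ref{lem:orbit}.

Now suppose that $\I(G)$ is infinite, and apply Lemma \ref{lem:orbit} to a translation invariant central mean $\m$ on $\I(G)$. No proper subgroup of $\I(G)$ is conull. Hence every element of $O(\m)$ has finitely many $\I(G)$-conjugates. The FC-center of $\I(G)$ is therefore conull, so $\I(G)$ is an FC-group.

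Let $Z$ be the FC-center of $G$. If $Z$ is infinite, enumerate it and choose distinct conjugacy classes $O_k\subseteq Z$ such that $O_k$ centralizes the first $k$ elements. This is possible because their conjugacy classes are centralized by a finite index normal subgroup. Any cluster point of the uniform measures on the $O_k$ is a commuting mean.

We may therefore assume that $Z$ is finite. Put $D=\I(G)\cap C_G(Z)$ and $Z_1=D\cap Z$. Then $D$ is an infinite FC-group which is normal in $G$, the subgroup $Z_1$ is central in $D$, and each element of $D\setminus Z_1$ has infinitely many $G$-conjugates.

\emph{Case 1: $D/Z_1$ has no nontrivial abelian $G$-invariant subgroup.} Then $D/Z_1$ is an FC-group with trivial center, so each of its elements has finite normal closure \cite[\S14.5]{Ro}. Distinct minimal normal subgroups of $D/Z_1$ commute. The abelian ones would generate an abelian characteristic subgroup, so all of them are nonabelian, and hence perfect. Let $\mathscr M$ be the set of their preimages in $D$. Distinct $M,M'\in\mathscr M$ also commute, since for $g\in M$ the map $h\mapsto[g,h]$ induces a homomorphism $M'/Z_1\to Z_1$.

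Assign to $d\in D\setminus Z_1$ the uniform measure on the finite nonempty set $\bigcup M\setminus Z_1$, where $M\in\mathscr M$ ranges over the groups contained in the normal closure of $dZ_1$ in $D$. Integrate against an atomless central mean on $D$, which exists by Lemma \ref{lem:diff}. The result is a central mean on $\bigcup\mathscr M\setminus Z_1$. It is atomless because the conjugacy classes in this set are infinite. Each point of this set commutes with all but finitely many others, so the mean is commuting.

\emph{Case 2: $V=A/Z_1$ is a nontrivial abelian $G$-invariant subgroup of $D/Z_1$.} Then $A$ is infinite. By Lemma \ref{lem:diff}, it carries a translation invariant central mean $\bm n$. The commutator defines a $G$-equivariant homomorphism $\iota:A\to\operatorname{Hom}(V,Z_1)$ into a compact abelian group. Let $C$ be the closure of its image. On continuous functions, $\iota$ carries $\bm n$ to the Haar measure of $C$.

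The dual group $\widehat C$ is generated by the characters $\varphi\mapsto\chi(\varphi(v))$, with $\chi\in\widehat{Z_1}$ and $v\in V$. It is therefore an equivariant quotient of the finite power $V^{\widehat{Z_1}}$, on which $G$ acts by acting on $V$ and permuting the coordinates. Applying (M2) to $\bm n$, taking powers, and pushing forward, we obtain finitely supported probability measures $q_k$ on $\widehat C$ which are asymptotically invariant under translations and under $G$.

Let $f_k$ be the Fourier transform of $q_k^{1/2}$. The continuous probability densities $|f_k|^2$ on $C$ are asymptotically $G$-invariant in $L^1(C)$. Their Fourier coefficients tend to $1$, so they concentrate at the identity. Hence any cluster point $\m$ of the atomless means $|f_k\circ\iota|^2\,\bm n$ is atomless and central. For $h\in A$, the group $C_A(h)$ is the preimage of an open subgroup of $C$, so $\m(C_A(h))=1$. Thus $\m$ is commuting.
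\end{proof}

\subsection{Proof of Theorem \ref{thm:yes}}
Stable groups have the Schmidt property, so assume that $G$ is not stable. Let $\m$ be a commuting mean and put $N=\{h:\m(C_G(h))=1\}$.

\emph{Step 1: controlling powers.} We may assume that
\begin{equation}\label{eq:powers}
\m(\{g:g^i=h\})=0\qquad\text{for all }i\geq1\text{ and }h\neq1.
\end{equation}
Otherwise, let $i\geq2$ be least such that the image of $\m$ under $g\mapsto g^i$ has an atom. Condition $\m\otimes\m$ on the nonnull invariant set $\{(g,h):g^i=h^i\}$, and take its image under $(g,h)\mapsto g^{-1}h$. Almost every pair commutes. So $(g^{-1}h)^i=1$ almost surely, while $(g^{-1}h)^j=g^{-j}h^j$ has atomless distribution for $0<j<i$. The new mean is atomless and central, satisfies \eqref{eq:powers}, and concentrates on $C_N(h)$ for each $h\in N$.

Using (M2), recursively choose finite symmetric sets $1\in S_1\subseteq S_2\subseteq\cdots$ exhausting $G$, and probability measures $p_j$ with finite supports $F_j\subseteq N\setminus\{1\}$, such that:
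\begin{enumerate}
\item[(a)] $\|p_j^s-p_j\|_1<2^{-j}$ for $s\in S_j$;
\item[(b)] $F_j$ centralizes $S_j\cap N$;
\item[(c)] $g^i\notin S_j\setminus\{1\}$ and $g^iS_j\subseteq S_{j+1}$ for $g\in F_j$ and $|i|\leq j$.
\end{enumerate}
Then $F_j$ and $F_l$ commute for $j\neq l$. Moreover,
\begin{equation}\label{eq:far}
\prod_{j=k}^ng_j^{i_j}\notin S_k\setminus\{1\}\qquad(g_j\in F_j,\ |i_j|\leq j).
\end{equation}
Indeed, otherwise the last nontrivial factor $g_l^{i_l}$ would lie in $S_l$, contrary to (c).

Take $\tau_j$ and $E_j\subseteq W_N$ from Lemma \ref{lem:select}. Corollary \ref{cor:rigid}, applied to the vectors $p_j^{1/2}$, gives $\sum_gp_j(g)\|p_j^g-p_j\|_1\to0$. Hence $\P(E_j)\to1$. Since $F_j$ centralizes every other $F_l$, we also have
\begin{equation}\label{eq:same}
\tau_l(\tau_j(w)w)=\tau_l(w)\qquad\text{for all }l\text{ and all }w\in E_j.
\end{equation}

\emph{Step 2: bits which are almost invariant under the $\tau_j$.} For $k\leq n$ and $w\in W_N$, let $q^w_{k,n}$ be the law of $\prod_{j=k}^n\tau_j(w)^{i_j}$, where the $i_j$ are independent and uniform in $\{1,\dots,j\}$. Let $U$ be the space of families $u=(u(h,k))_{h\in G,k\in\N}$ whose entries each consist of an exponential variable and a fair bit, all independent. Let $G$ act by $(su)(h,k)=u(hs,k)$.

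Use the exponential variables in $u(\cdot,k)$ and the measure $q^w_{k,n}$ to select a site $h$ by the coupling, and let $f_{k,n}(w,u)$ be the bit at $(h,k)$. Put $f_{k,n}=0$ for $k>n$. Then $f_{k,n}(sw,su)$ is the bit of $u$ at the site selected by $q^{sw}_{k,n}*\delta_s$.

Let $X=W_N\times\{0,1\}^{G\times\N}$, where $G$ acts on the second factor by $(ty)(s,k)=y(st,k)$. Let $\lambda_n$ be the law of $(w,y)$ with $y(s,k)=f_{k,n}(sw,su)$. This measure is $G$-invariant.

Let $k\leq j\leq n$, $w\in E_j$, and $s=\tau_j(w)$. By \eqref{eq:same} we have $q^{sw}_{k,n}=q^w_{k,n}$, and right translation by $s$ changes this measure by at most $2/j$. So \eqref{eq:c2} gives
\begin{equation}\label{eq:inv}
\lambda_n(\{w\in E_j,\ y(\tau_j(w),k)\neq y(1,k)\})\leq2/j .
\end{equation}

Next let $s\in S_K\setminus\{1\}$ and $n\geq2K$. With probability at least $1-2^{1-K}$, we have $\tau_j(sw)=s\tau_j(w)s^{-1}$ for all $j\geq K$. In that event, for $K\leq k\leq n$, the measure $q^{sw}_{k,n}*\delta_s=\delta_s*q^w_{k,n}$ is singular to $q^w_{k,n}$ by \eqref{eq:far}. The two selected bits are then independent, and independent over $k$. Hence
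\begin{equation}\label{eq:free}
\lambda_n(\{y(s,k)=y(1,k)\text{ for all }K\leq k\leq2K\})\leq3\cdot2^{-K}.
\end{equation}

\emph{Step 3: the limit.} The measures $\lambda_n$ have the same marginal on $W_N$. By weak${}^*$ compactness in $L^\infty(W_N)$, a subsequence converges on every product of a measurable set with a cylinder set, to an invariant probability measure $\lambda$. The sets in \eqref{eq:inv} and \eqref{eq:free} are finite disjoint unions of such products, so both inequalities hold for $\lambda$. By \eqref{eq:free}, the action $G\cc(X,\lambda)$ is essentially free.

Lift $\tau_j|_{E_j}$ to a local section of this action, and extend it to an element $T_j$ of the full group. Since $\P(E_j)\to1$, the $T_j$ are asymptotically equivariant and move a set of measure tending to $1$. They asymptotically preserve each coordinate $w(h)$ by (b), and each coordinate $y(1,k)$ by \eqref{eq:inv}. By asymptotic equivariance, the same holds for each $y(s,k)$. So $(T_j)$ is asymptotically central.

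A subsequence retains these properties on almost every ergodic component \cite[Lemma 2.2]{KT2}, and almost every component is free. \qed

\section{An inner amenable group without the Schmidt property}

Fix an odd prime $p$. Vector spaces in this section are over $\F_p$, and $r^*$ denotes the adjoint of $r$ with respect to a bilinear form.

\subsection{A cyclic module with many finite submodules}

\begin{lemma}\label{lem:module}
There are a vector space $M$ with a nondegenerate symmetric bilinear form, finite nondegenerate subspaces $H_0\subseteq H_1\subseteq\cdots$ with union $M$, and finite subspaces $N_k$ with $|N_k|\to\infty$, such that:
\begin{enumerate}
\item[(i)] $M$ is a cyclic module over the unital algebra $R$ generated by three self-adjoint operators $a,b,c$, each of which preserves every $N_k$;
\item[(ii)] for each $k$ there is a nonunital adjoint preserving algebra homomorphism $r\mapsto\tilde r$ from $\End(H_k)$ to $\End(M)$, such that $\tilde r$ extends $r$ and preserves $N_j$ for all $j>k$.
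\end{enumerate}
\end{lemma}

\begin{proof}
We construct $H_k$ together with self-adjoint operators $a_k,b_k,c_k$ and a nonzero vector $z_k$. Start with $H_0=\F_p$, its usual form, the zero operators, and $z_0=1$.

Let $H=H_k$ have basis $h_1,\dots,h_d$. Let $T$ have basis $t_1,\dots,t_d$, and put $Q=H\oplus T$, with dual space $Q'$. Give $L=H\oplus Q\oplus Q'$ the form
\[
\langle(x,q,\psi),(x_1,q_1,\psi_1)\rangle=\langle x,x_1\rangle+\psi(q_1)+\psi_1(q).
\]
Let $J$ be a finite field extension of $\F_p$ with $\dim J\geq\dim L$, carrying its trace form. Let $H_{k+1}$ be the orthogonal sum of $L$ and $J$, and embed $H_k$ isometrically by $x\mapsto(x,x,0)$. Put $N_{k+1}=Q'$ and $z_{k+1}=1_J$.

We need several operators on $H_{k+1}$. For $r\in\End(H)$ and $u\in\End(Q)$ define
\[
r^+=r\oplus(r\oplus0_T)\oplus(r^*\oplus0_T)^{\mathsf t}\oplus0_J,\qquad u^\natural=0_H\oplus u\oplus u^{\mathsf t}\oplus0_J,
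\]
where $\mathsf t$ denotes the transpose. The map $r\mapsto r^+$ is an adjoint preserving homomorphism, and $r^+$ extends $r$ and preserves $N_{k+1}$. Iterating this map gives (ii). Each $u^\natural$ is self-adjoint and preserves $N_{k+1}$.

Let $u_1,u_2\in\End(Q)$ vanish on $H$, with $u_1t_i=t_{i+1}$ (where $t_{d+1}=0$) and $u_2t_i=h_i$. Let $u_3$ vanish on $T$, with $u_3x=\langle x,z_k\rangle t_1$ for $x\in H$. Let $\gamma$ vanish on $L$ and act on $J$ as multiplication by a generator of $J^\times$. Let $\beta$ vanish on $L$ and map $J$ onto
\[
C=\{(x,0,\psi):\psi|_H=-\langle x,\cdot\rangle\},
\]
which is the orthogonal complement of $H_k+N_{k+1}$ in $L$. Finally let $\epsilon(y)=\langle y,(z_k,0,0)\rangle1_J$. Define
\[
a_{k+1}=a_k^++u_1^\natural+\gamma,\qquad
b_{k+1}=b_k^++u_2^\natural+\beta+\beta^*,\qquad
c_{k+1}=c_k^++u_3^\natural+\epsilon+\epsilon^* .
\]

These operators are self-adjoint. They preserve $N_{k+1}$, because $\gamma,\beta,\beta^*,\epsilon,\epsilon^*$ vanish there. For $x\in H_k$ we have
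\[
a_{k+1}x=a_kx,\qquad b_{k+1}x=b_kx,\qquad c_{k+1}x=c_kx+\langle x,z_k\rangle(t_1+1_J).
\]
Since $z_{k+1}$ is orthogonal to $H_k+N_{k+1}$, all later $c_j$ agree with $c_{k+1}$ on this subspace. So the operators stabilize pointwise to self-adjoint operators $a,b,c$ on $M=\bigcup_kH_k$, which preserve every $N_k$.

It remains to show that a submodule $M_0$ containing $H_k$ contains $H_{k+1}$. The formula for $c$ gives $t_1+1_J\in M_0$. For $n\geq d$ we have $a^n(t_1+1_J)=\gamma^n1_J$, so $J\subseteq M_0$. Then $t_1\in M_0$, and applying $a$ gives $T\subseteq M_0$. Since $\beta^*$ takes values in $J$, we have $bt_i\in(0,h_i,0)+J$. Thus $M_0$ contains $Q$, and hence also the first summand of $L$. Finally $M_0$ contains $bJ=C$, which projects onto $Q'$. So $H_{k+1}\subseteq M_0$.
\end{proof}

\subsection{The group}
Give $V=M^2\oplus M^2$ the symplectic form $\omega((u,u'),(v,v'))=\langle u,v'\rangle-\langle u',v\rangle$. Let $\Lambda\leq\mathrm{Sp}(V)$ be generated by
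\begin{itemize}
\item the operators $g\oplus(g^*)^{-1}$, for $g$ in the elementary group $\mathrm{EL}_2(R)$;
\item the operators $1+\tilde y$, for $1+y\in\mathrm{Sp}(H_k^4)$ and $k\geq0$, with Lemma \ref{lem:module}.(ii) applied to each matrix entry.
\end{itemize}
Operators of the second kind are symplectic automorphisms because $r\mapsto\tilde r$ preserves products and adjoints. They show that $\Lambda$ is transitive on $V\setminus\{0\}$. Each element of $\Lambda$ preserves $N_k^4$ for all large $k$.

Let $K=V\times\F_p$ be the Heisenberg group, with product $(v,s)(w,t)=(v+w,s+t+\omega(v,w))$ and center $Z=\{0\}\times\F_p$. Write $\bar k$ for the image of $k\in K$ in $V$. Then
\begin{equation}\label{eq:conj}
k(v,s)k^{-1}=(v,s+2\omega(\bar k,v)).
\end{equation}
Let $\Phi$ be a free group of countably infinite rank mapping onto $\Lambda$, and put
\[
G=K\rtimes\Phi .
\]
Each element of $G$ normalizes the finite set $N_k^4\times\F_p$ for all large $k$. Hence $G$ is inner amenable.

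We use two results on relative property (T). First, $(R^2\rtimes\mathrm{EL}_2(R),R^2)$ has property (T) for every finitely generated unital ring $R$ \cite{Ka}. Second, let a countable group $\Gamma$ act on a countable abelian group $A$. By \cite{CT,Io}, $(A\rtimes\Gamma,A)$ has property (T) if and only if the following holds:
\begin{enumerate}
\item[$(\dagger)$] if probability measures on $\widehat A$ are asymptotically $\Gamma$-invariant in total variation and converge weakly to $\delta_0$, then their masses at $0$ tend to $1$.
\end{enumerate}

Condition $(\dagger)$ depends only on the image of $\Gamma$ in $\operatorname{Aut}(A)$. Now $M^2$ is a quotient of $R^2$, and the generators of the first kind act on each summand $M^2$ of $V$ as the whole of $\mathrm{EL}_2(R)$. So each summand has relative property (T) in $V\rtimes\Phi$, and hence so does $V$. Since $Z$ is finite, $(G,K)$ has property (T) as well.

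\subsection{Proof of Theorem \ref{thm:no}}
Let $G\cc(X,\mu)$ be free and ergodic, and let $G$ act on $X\times G$ by $g(x,k)=(gx,gkg^{-1})$. We show that there are no probability measures $\nu_n$ on $X\times(G\setminus\{1\})$, with $X$-marginals bounded by a fixed multiple of $\mu$, such that
\begin{enumerate}
\item[(a)] $\|g\nu_n-\nu_n\|\to0$ for every $g\in G$;
\item[(b)] $\nu_n(\{(x,k):x\in B,\ kx\notin B\})\to0$ for every measurable $B\subseteq X$.
\end{enumerate}
This suffices. An asymptotically central sequence with $\liminf_n\mu(\{T_n\neq1\})>0$ gives such measures, namely the laws of $(x,T_n(x))$ conditioned on $T_n(x)\neq1$. So does an inner amenability sequence in the sense of \cite[Definition 3.1]{KT1}, after removing its vanishing mass on $X\times\{1\}$.

Suppose that the $\nu_n$ exist. The only central mean on the free group $\Phi$ is $\delta_1$, so we may assume that they are supported on $X\times K$.

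\emph{Step 1: eigenfunctions.} Fix a primitive complex $p$th root of unity $\zeta$. Call a measurable $f:X\to\mathbb C$ a {\bf $v$-eigenfunction} if $f(kx)=\zeta^{\omega(\bar k,v)}f(x)$ for all $k\in K$. We claim that there is a nonzero $v$-eigenfunction with $v\neq0$.

Partition $X$ into the $p$ translates of a fundamental domain for $Z$. Let $\Delta$ be the set of $(x,k)\in X\times(K\setminus\{1\})$ with $x$ and $kx$ in the same piece. By (b), $\nu_n(\Delta)\to1$. Given $x$ and $v$, at most one $k$ with $\bar k=v$ has $(x,k)\in\Delta$, and none does if $v=0$.

Let $\eta_n\in L^2(X\times K)$ be $1_\Delta$ times the square root of the density of $\nu_n$. These vectors are asymptotically $G$-invariant, and $\|\eta_n\|\to1$. The bounded operator $F:L^2(X\times K)\to L^2(X\times(V\setminus\{0\}))$ given by
\[
(F\eta)(x,v)=\sum_{s\in\F_p}\zeta^s\eta(x,(v,s))
\]
satisfies $\|F\eta_n\|=\|\eta_n\|$. By relative property (T), the distance from $\eta_n$ to the $K$-invariant vectors tends to $0$. So $F\eta\neq0$ for some $K$-invariant $\eta$. By \eqref{eq:conj}, $(F\eta)(\cdot,v)$ is a $2v$-eigenfunction, which proves the claim.

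\emph{Step 2: a random subspace of finite index.} Let $X_v$ be the essential union of the supports of the $v$-eigenfunctions. These supports are $K$-invariant, so by patching there is a $v$-eigenfunction $f_v$ with $|f_v|=1_{X_v}$. We have $X_v\cap X_w\subseteq X_{v+w}$ and $gX_v=X_{gv}$. Hence $U(x)=\{v:x\in X_v\}$ is a subspace of $V$, with $U(gx)=gU(x)$.

By Step 1 and transitivity, $\mu(X_v)$ equals a constant $\alpha>0$ for $v\neq0$. So for each finite subspace $E\leq V$, the function $1/[E:E\cap U(x)]$ has integral at least $\alpha$. As $E$ increases to $V$, these functions decrease to $1/[V:U(x)]$. By ergodicity, $[V:U(x)]$ is almost surely a finite constant $d$. Let $A(x)$ be the annihilator of $U(x)$ in the compact group $\widehat V=\operatorname{Hom}(V,\F_p)$. It has $d$ elements.

\emph{Step 3: the contradiction.} Put $\chi(x,k)=\omega(\bar k,\cdot)\in\widehat V$. By (b), $f_v(kx)-f_v(x)\to0$ in $\nu_n$-measure. Thus, for each $v$,
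\[
\nu_n(\{(x,k):v\in U(x),\ \chi(x,k)(v)\neq0\})\to0 .
\]
Fix a compatible translation invariant metric on $\widehat V$. By compactness, a functional which vanishes on a sufficiently large finite subset of $U(x)$ is close to $A(x)$. Let $\psi(x,k)$ be a nearest point of $A(x)$ to $\chi(x,k)$, chosen measurably. Using the bound on the marginals, we obtain $\chi-\psi\to0$ in $\nu_n$-measure.

For $g\in G$, the points $\psi(g(x,k))$ and $g\psi(x,k)$ lie in the finite set $A(gx)$, and their distances to $g\chi(x,k)$ tend to $0$ in $\nu_n$-measure. They therefore coincide with probability tending to $1$. By (a), the laws of $\chi-\psi$ are asymptotically invariant in total variation, and they converge weakly to $\delta_0$. Condition $(\dagger)$ now shows that $\chi(x,k)\in A(x)$ with probability tending to $1$.

However, the numbers $\mu(\{x:\omega(v,\cdot)\in A(x)\})$, for $v\neq0$, are all equal by transitivity. Their sum is at most $d$, because $\omega$ is nondegenerate. So they all vanish, and $\bar k=0$ with probability tending to $1$. This contradicts $\nu_n(\Delta)\to1$.

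Finally, $\I(G)$ contains $Z$, and it is finite by Theorem \ref{thm:yes}. Since $V\rtimes\Phi$ has no nontrivial finite normal subgroup, $\I(G)=Z$. \qed

\end{document}
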